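# On asymptotic stability of periodic waves of sine-Gordon type equations in 3D

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\phi_{tt}-\Delta\phi+W'(\phi)=0$ in $\mathbb R\times\mathbb R^3$, with $W$ smooth, periodic and not constant. We prove that every stationary monotone planar periodic wave is asymptotically stable under small, smooth, compactly supported perturbations. The perturbation stays small in $H^1$, decays uniformly at almost the rate of free waves, and scatters. For the sine-Gordon equation we deduce that a periodic travelling wave is nonlinearly stable exactly when it is spectrally stable. The proof applies Strichartz estimates for one dimensional periodic operators, in the spirit of Cuccagna and Visciglia, along the rays of a hyperboloidal foliation.

## §1 Introduction

Let $\phi$ be a real valued solution of
$$\phi_{tt}-\Delta\phi+W'(\phi)=0,\qquad t\in\mathbb R,\quad x=(y,x_3)\in\mathbb R^2\times\mathbb R.\tag{1.1}$$
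The main example is the sine-Gordon equation, $W(\phi)=1-\cos\phi$. Our subject is the long time behavior of localized perturbations of a planar periodic wave $\Phi(x_3)$. We make two assumptions.

**(H1)** $W\in C^\infty(\mathbb R,\mathbb R)$ is $2\pi$-periodic and not constant.

**(H2)** $\Phi''=W'(\Phi)$, $\Phi'>0$, and $\Phi(z+\ell)=\Phi(z)+2\pi$ for some $\ell>0$.

There is such a $\Phi$ for every value of $\frac12\Phi'^2-W(\Phi)$ larger than $-\min W$. It describes an infinite lattice of parallel kinks. The linearization of (1.1) at $\Phi$ is
$$\psi_{tt}-\Delta_y\psi+h_0\psi=0,\qquad h_0=-\partial_{x_3}^2+W''(\Phi(x_3)).\tag{1.2}$$
Since $h_0\Phi'=0$ and $\Phi'>0$, the periodic operator $h_0$ has $\inf\sigma(h_0)=0$. For sine-Gordon it is a Lamé operator with two bands. In general we allow infinitely many bands.

**Theorem 1.1.** *Assume (H1)–(H2) and let $R>0$. There are $\epsilon_0,C>0$ with the following property. Let $\psi_0,\psi_1$ be smooth and supported in $|x|\le R$, with*
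$$\epsilon:=\|\psi_0\|_{H^{17}}+\|\psi_1\|_{H^{16}}\le\epsilon_0 .$$
*Let $\phi=\Phi+\psi$ solve (1.1) with $(\psi,\psi_t)(0)=(\psi_0,\psi_1)$. Then for all $t\ge0$*
$$\|\psi(t)\|_{H^1}+\|\psi_t(t)\|_{L^2}\le C\epsilon,\tag{1.3}$$
$$\|\psi(t)\|_{L^\infty}\le C\epsilon\,\langle t\rangle^{-1}\log^2(2+t).\tag{1.4}$$
*Moreover (1.2) has a solution $\psi_+\in C(\mathbb R,H^1)\cap C^1(\mathbb R,L^2)$ such that*
$$\lim_{t\to\infty}\Big(\|\psi(t)-\psi_+(t)\|_{H^1}+\|\partial_t\psi(t)-\partial_t\psi_+(t)\|_{L^2}\Big)=0.\tag{1.5}$$

A periodic travelling wave is a nonconstant solution $\varphi(x_3-ct)$ with $\varphi$ periodic modulo $2\pi$. It is *subluminal* if $|c|<1$, and *rotational* if $\varphi'$ has no zeros. For sine-Gordon, the subluminal rotational waves are exactly the spectrally stable ones. This was stated by Scott [Sco] and proved in [JMMP]. We obtain the nonlinear form of this classification in 3D.

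**Theorem 1.2.** *Assume (H1), let $\varphi(x_3-ct)$ be a periodic travelling wave, and write $\phi=\varphi(x_3-ct)+\psi$. Consider smooth data for $\psi$ supported in $|x|\le R$, of size $\epsilon$ in $H^{19}\times H^{18}$.*

1. *If the wave is subluminal and rotational, then for every $R$ the estimate (1.4) holds for all small $\epsilon$.*
2. *If $W=1-\cos\phi$ and the wave is of any other type, there are $R,\eta,C>0$ and data with arbitrarily small $\epsilon$ such that $\|\psi(t)\|_{L^2}\ge\eta$ for some $0\le t\le C|\log\epsilon|$. In particular (1.4) fails.*

For dissipative equations the stability of periodic waves under localized perturbations is well understood, see [Sch, JNRZ]. For Hamiltonian equations, passing from spectral stability to nonlinear asymptotic stability has been an open problem, see [BNR, R].

For KdV one has linear asymptotic stability [R], long time asymptotics by inverse scattering [MT], and the recent theorem of Bukieda and de Rijk [BR], which uses conserved quantities to prove nonlinear stability up to a phase modulation. Scattering is known near some states of constant modulus, where the linearization has constant coefficients [GNT]. For equations of the form (1.1), the closest results are orbital stability under periodic perturbations in 2D [AP] and asymptotic stability of a single planar $\phi^4$ kink in 3D [C1]. To our knowledge, Theorem 1.1 is the first asymptotic stability theorem for a periodic wave of a non integrable Hamiltonian equation whose linearization cannot be reduced to constant coefficients by a symmetry.

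The main idea comes from Cuccagna and Visciglia [CV]. Bloch waves in 1D decay only like $t^{-1/3}$, but this yields a Strichartz estimate with time exponent $6$ for finite energy data, and [CV] shows that such an estimate can control radiation on a periodic background. There the nonlinearity must vanish to order seven at the origin. Here it is quadratic, and $h_0$ has no gap at $0$. In 3D this is the critical situation in which small solutions of wave equations can blow up [J].

We use the Lorentz invariance in $(t,y)$. Along each ray $(t,y)=s(\langle p\rangle,p)$ the problem becomes a 1D periodic wave equation, and the spreading in $y$ multiplies the quadratic terms by $1/s$. This factor is not integrable at infinity, but it belongs to $L^{6/5}$. So an $L^6_sL^\infty$ estimate on each ray makes the interaction integrable.

Several other tools are borrowed.

- Hyperboloids and the reduction to rays go back to Klainerman [Kl], see also [LM] and, for product spaces, [HS].
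- Using the phase as a coordinate is common in the dissipative theory.
- The divergence structure is exploited as in [Ka].
- The sign of the third derivative of the quasimomentum is used in [Ko, DFY]. Dispersive estimates for periodic Klein–Gordon equations with generic positive mass are in [C2]. We need mass zero and prove the estimate in §6–§7.
- Part 2 of Theorem 1.2 follows from [JMMP] by a standard argument, compare [SS].

We do not treat space dimensions 1 and 2, or data without compact support. We make no attempt to optimize the logarithms or the number of derivatives.

**Notation.** Constants $C,c$ depend only on $W$, the wave and $R$. We set $\langle p\rangle=(1+|p|^2)^{1/2}$. Indices $a,b$ refer to $y_1,y_2$, the index $\alpha$ refers to $t,y_1,y_2$, and repeated indices are summed. We write $\partial=(\partial_t,\partial_{y_1},\partial_{y_2})$ and
$$\Box=\partial_t^2-\Delta_y,\qquad Q(f,g)=f_tg_t-\nabla_yf\cdot\nabla_yg,\qquad K_a=t\partial_{y_a}+y_a\partial_t .$$
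Thus $\partial,\Box,Q,K$ do not involve the third space variable. The full gradient is $\nabla_{t,x}$.

## §2 Hodograph variables and set up

After rescaling $(t,x)$ and $W$ we may assume $\ell=1$. We take $R\ge1$ and shift time so that the data are given at $t=s_0:=R+1$.

The function $\psi$ solves $\psi_{tt}-\Delta\psi=W'(\Phi)-W'(\Phi+\psi)$. The right side is bounded in $H^1$ by $C\|\psi\|_{H^1}$. Hence the $H^2$ norm, and so the $L^\infty$ norm, stays finite, and Moser's inequality propagates the higher norms. Therefore $\psi$ is global and smooth, and is $O(\epsilon)$ in $C^{15}$ on each bounded time interval. For $t\ge s_0$ it is supported in
$$\mathcal C=\{t\ge s_0,\ |x|\le t-1\}.$$

Put $s=(t^2-|y|^2)^{1/2}$. For $s\ge s_0$ let $\mathcal H_s$ be the corresponding level set in $t>0$, parametrized by $x\in\mathbb R^3$, and let $\|\cdot\|_s$ be the norm of $L^2(\mathcal H_s,dx)$. Then $dt\,dx=(s/t)\,ds\,dx$. On $\mathcal C$ we have $s^2\ge2t-1$. So $\mathcal C\cap\{s\le s_1\}$ is compact for every $s_1$, and $s\ge s_0$ on $\mathcal C\cap\{t\ge t_1\}$, where $t_1=(s_0^2+1)/2$.

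For each $(t,y)$ such that $\partial_{x_3}\phi(t,y,\cdot)>0$, define the displacement $w$ of the level sets by
$$\phi\big(t,y,z+w(t,y,z)\big)=\Phi(z).\tag{2.1}$$
When dealing with $w$ we write $x=(y,z)$. The function $w$ is smooth and supported in $\mathcal C$. For small $\epsilon$ it is defined for $s_0\le t\le t_1$, and the implicit function theorem gives
$$\|w\|_{C^{15}([s_0,t_1]\times\mathbb R^3)}\le C\epsilon.\tag{2.2}$$

For a smooth positive 1-periodic function $\varrho$ let $L_\varrho=-\varrho^{-1}\partial_z\varrho\,\partial_z$, which is selfadjoint in $L^2(\varrho\,dz)$. Set
$$\rho=\Phi'^2,\qquad b=\Phi''/\Phi',\qquad L=L_\rho=-\partial_z^2-2b\,\partial_z,\qquad q=1+w_z .$$
By (H1), $\rho$ is not constant. Also $h_0(\Phi'g)=\Phi'Lg$.

**Lemma 2.1.** *With $\nu=-q^{-2}\big(Q(w,w)+2w_z+w_z^2\big)$ we have*
$$\Box w+Lw=\mathcal N:=\frac2qQ(w,w_z)+\nu w_{zz}+\frac bq\big(Q(w,w)-w_z^2\big).\tag{2.3}$$
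*Furthermore*
$$\mathcal N=\partial_tG_0+\partial_{y_a}G_a+\rho^{-1}\partial_z(\rho G_3),\tag{2.4}$$
$$G_0=\frac{w_tw_z}{q},\qquad G_a=-\frac{w_{y_a}w_z}{q},\qquad G_3=\frac{Q(w,w)-3w_z^2-2w_z^3}{2q^2}.$$

*Proof.* The function $\theta=\Phi^{-1}(\phi)$ solves
$$\theta_{tt}-\Delta\theta+b(\theta)\big(\theta_t^2-|\nabla\theta|^2+1\big)=0 .$$
In the new variables $\theta=z$. The derivative $\partial_{x_3}$ becomes $q^{-1}\partial_z$, and $\partial_\alpha$ becomes $\partial_\alpha-q^{-1}w_\alpha\partial_z$. Since $2b=\rho'/\rho$, the equation becomes
$$\partial_t\Big(\frac{w_t}q\Big)-\partial_{y_a}\Big(\frac{w_{y_a}}q\Big)=\frac1\rho\,\partial_z\Big(\rho\,\frac{q^2-1+Q(w,w)}{2q^2}\Big).$$
Subtracting the linear terms shows that $\Box w+Lw$ equals the right side of (2.4). Expanding the same equation and multiplying by $q$ gives (2.3). ∎

We measure first derivatives in two ways:
$$|f|_e=\frac st|\partial f|+\frac1t|Kf|+|f_z|,\qquad [f]=|\partial f|+\frac1s|Kf|+|f_z| .$$
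Clearly
$$|f|_e\le[f]\le(t/s)|f|_e.\tag{2.5}$$
Let $p=y/s$, and let $f_s$ be the derivative in $s$ at fixed $(p,z)$. Then
$$f_s=\frac stf_t+\frac{y_a}{st}K_af,$$
$$Q(f,g)=\frac{s^2}{t^2}f_tg_t+\frac{y_a}{t^2}(f_tK_ag+g_tK_af)-\frac1{t^2}K_af\,K_ag .$$
Hence
$$|f_s|\le C[f],\qquad |Q(f,g)|\le C[f]\,|g|_e.\tag{2.6}$$

Let $\Gamma$ stand for any of $\partial_t,\partial_{y_a},K_a$, and let $Z$ stand for any $\Gamma$ or for $\partial_z$. We write $\Gamma^I,Z^I$ for strings of length $|I|$, and set
$$|w|_{e,n}=\sum_{|I|\le n}|Z^Iw|_e,\qquad[w]_n=\sum_{|I|\le n}[Z^Iw].$$
Each $\Gamma$ commutes with $\Box+L$ and with $\partial_z$. Each $Z$ satisfies $ZQ(f,g)=Q(Zf,g)+Q(f,Zg)$.

The field $\partial_z$ does not commute with $L$, so we use a substitute. Set
$$\rho_j=\rho^{(-1)^j},\qquad L_j=L_{\rho_j},\qquad D_0=1,\qquad D_{j+1}=\rho_j\partial_zD_j .$$
From $\rho_j\partial_zL_j=L_{j+1}\rho_j\partial_z$ we get $D_jL=L_jD_j$. For $j\ge1$ we have $D_j=\sum_{i=1}^jc_{ji}(z)\partial_z^i$, with smooth periodic coefficients, $c_{jj}>0$, and no term of order zero. By triangularity,
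$$\sum_{j+|I|\le n}|D_j\Gamma^Iw|_e\approx|w|_{e,n},\qquad\sum_{j+|I|\le n}|\partial_zD_j\Gamma^Iw|\approx\sum_{|I|\le n}|\partial_zZ^Iw|.\tag{2.7}$$

**Lemma 2.2.** *At points where $[w]_7\le1/2$ the following hold.*

1. *For $|I|\le13$ we have $|G|+|Z^I\mathcal N|\le C[w]_7|w|_{e,14}$.*
2. *For $f=D_j\Gamma^Iw$ with $j+|I|\le14$,*
$$\Big|\Box f+L_jf-\frac2qQ(w,f_z)-\nu f_{zz}\Big|\le C[w]_7|w|_{e,14}.$$

*Proof.* The bound for $G$ follows from (2.6).

Call a *monomial* a product of factors $\partial_zZ^Jw$ and $Q(Z^Jw,Z^{J'}w)$ containing at least two copies of $w$, multiplied by a smooth function of $(z,w_z)$ which is periodic in $z$. Its *weight* is the sum of the lengths of its strings. Then $\mathcal N$ is a sum of monomials of weight at most $1$, and each $Z$ raises the weight by at most $1$.

In a monomial of weight at most $15$, all strings but one have length at most $7$. If none has length $15$, then (2.5) and (2.6) bound the monomial by $C[w]_7|w|_{e,14}$. This proves 1.

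For 2, we have $\Box f+L_jf=D_j\Gamma^I\mathcal N$. A string of length $15$ appears only if $14$ derivatives all fall on $w_{zz}$, or all on the second argument of $Q(w,w_z)$. These terms coincide with the terms containing a string of length $15$ in $\frac2qQ(w,f_z)+\nu f_{zz}$. The remaining terms of both expressions are monomials of the kind just estimated. ∎

## §3 Linear estimates on rays and on hyperboloids

This section collects the four linear estimates used in §4 and §5. The first is the only one which needs $\rho$ to be nonconstant.

**Lemma 3.1 (Strichartz estimate).** *Let $\varrho$ be smooth, positive, 1-periodic and not constant. Let $I=[S,S']$, and let $f\in C^\infty(I,H^\infty(\mathbb R))$ solve $f_{ss}+L_\varrho f=F$. Then*
$$\|f_z\|_{L^6(I,L^\infty_z)}\le C_\varrho\Big(\|f_s(S)\|_{H^3}+\|f_z(S)\|_{H^3}+\|F\|_{L^1(I,H^3)}\Big).$$

We postpone the proof to §7.

Let $d\mu=t^{-2}dy=\langle p\rangle^{-2}dp$. As a measure on the set of rays, $\mu$ does not depend on $s$.

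**Lemma 3.2 (Sobolev inequalities).** *For fixed $s$ and $z$, every smooth function $g$ on $\mathcal H_s$ satisfies*
$$\sup_yt^2|g|^2\le C\sum_{|J|\le2}\int|K^Jg|^2dy,\tag{3.1}$$
$$\sup_y|g|^2\le C\sum_{|J|\le2}\int|K^Jg|^2d\mu.\tag{3.2}$$

*Proof.* In the coordinates $y$ on $\mathcal H_s$ we have $K_a=t(y)\partial_a$ and $t^2\partial_a\partial_b=K_aK_b-(y_a/t)K_b$. On the disc $|y'-y|\le t(y)/2$ we have $t(y')\approx t(y)$. Both bounds follow from the rescaled embedding $H^2\subset L^\infty$ on this disc. ∎

Write $E(f,s)=\big\||f|_e\big\|_s$.

**Lemma 3.3 (energy estimate).** *There is $c_0\in(0,1/2]$ with the following property. On $s_0\le s\le s_1$, let $w$ be smooth and supported in $\mathcal C$, with $[w]_1\le c_0$, and define $q,\nu$ as in §2. Let $f$ be real, smooth in $(t,y)$ with values in $H^\infty_z$, and zero for $|y|\ge t-1$. If*
$$\Box f+L_jf-\frac2qQ(w,f_z)-\nu f_{zz}=F,$$
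*then*
$$E(f,s)^2\le CE(f,s_0)^2+C\int_{s_0}^s\Big(\|F\|_\sigma E(f,\sigma)+\sup_{\mathcal H_\sigma}[w]_1\,E(f,\sigma)^2\Big)d\sigma .$$
*In particular, for $w=0$,*
$$E(f,s)\le CE(f,s_0)+C\int_{s_0}^s\|F\|_\sigma\,d\sigma.\tag{3.3}$$

*Proof.* Let $\varrho=\rho_j$, and let $X=X^\alpha\partial_\alpha$ be the vector field $q^{-1}Q(w,\cdot)$. Using
$$2f_tf_{\alpha z}=\partial_\alpha(f_tf_z)+\partial_z(f_tf_\alpha)-\partial_t(f_\alpha f_z)$$
we find
$$\varrho f_tF=\partial_tJ^0+\partial_{y_a}J^a+\partial_zJ^3+\mathcal R,\tag{3.4}$$
where
$$\begin{aligned}
J^0&=\tfrac12\varrho\big(f_t^2+|\nabla_yf|^2+(1+\nu)f_z^2\big)+\varrho f_z(Xf-X^0f_t),\\
J^a&=-\varrho f_t(f_{y_a}+X^af_z),\qquad J^3=-\varrho f_t\big((1+\nu)f_z+Xf\big),\\
\mathcal R&=\big(\partial_z(\varrho\nu)+\varrho\,\partial_\alpha X^\alpha\big)f_tf_z-\tfrac12\varrho\nu_tf_z^2-\varrho(\partial_tX^\alpha)f_\alpha f_z+\partial_z(\varrho X^\alpha)f_\alpha f_t .
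\end{aligned}$$
The flux density through $\mathcal H_s$ is
$$J^0-\frac{y_a}tJ^a=\frac\varrho2\Big(\frac{s^2}{t^2}f_t^2+\frac{|Kf|^2}{t^2}+(1+\nu)f_z^2\Big)+\frac\varrho qf_z\Big(Q(w,f)-w_s\frac stf_t\Big).$$
By (2.6) it is comparable to $|f|_e^2$ if $c_0$ is small.

The first three terms of $\mathcal R$ are bounded by $C[w]_1(|\partial f|+|f_z|)|f_z|$. The last one equals
$$f_t\big(\partial_z(\varrho/q)\,Q(w,f)+(\varrho/q)\,Q(w_z,f)\big).$$
So (2.6) gives $(s/t)|\mathcal R|\le C[w]_1|f|_e^2$. Now integrate (3.4) between $\mathcal H_{s_0}$ and $\mathcal H_s$, using $dt\,dx=(s/t)\,ds\,dx$. ∎

The last lemma lets us return to the slices $t=\mathrm{const}$. Let $\Lambda_j=(-\Delta_y+L_j)^{1/2}$ in $L^2(\mathbb R^3,\rho_jdx)$, so that $\|\Lambda_jg\|_{L^2}\approx\|\nabla g\|_{L^2}$. Call $g$ *regular* if its spectral support for $\Lambda_j$ is a compact subset of $(0,\infty)$. Regular functions are dense in $L^2$.

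**Lemma 3.4.** *Let $g$ be regular and $f=\Lambda_j^{-1}e^{-it\Lambda_j}g$. For $F$ supported in $\mathcal C$ and $T\ge t_1$,*
$$\int_T^\infty\!\!\int|F|\,|\nabla_{t,x}f|\,dx\,dt\le C\|g\|_{L^2}\int_{s_0}^\infty\|1_{\{t\ge T\}}F\|_s\,ds .$$

*Proof.* Apply (3.4) with $w=0$ to the real and imaginary parts of $f$, which solve the homogeneous equation. Integrate over $0<t<\min(T',\sqrt{s^2+|y|^2})$. Both parts of the upper boundary carry nonnegative flux, so letting $T'\to\infty$ gives $E(f,s)\le C\|g\|_{L^2}$. Since $(s/t)|\nabla_{t,x}f|\le|f|_e$, the claim follows from Cauchy–Schwarz on each $\mathcal H_s$. ∎

## §4 Global bounds for equation (2.3)

Set
$$\mathcal E(s)=\big\||w|_{e,14}\big\|_s,\qquad M(s)=\sup_{\mathcal H_s}\,[w]_7 .$$
Suppose that $w$ is defined for $s_0\le s\le s_1$, and let $\delta=\sup_{[s_0,s_1]}\mathcal E$. By (2.5),
$$\big\|[w]_{14}\big\|_{L^2(\mathcal H_s,\,d\mu\,dz)}\le\delta/s.\tag{4.1}$$
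Apply (3.2) to the functions
$$\partial Z^Iw,\qquad s^{-1}KZ^Iw,\qquad\partial_zZ^Iw\tag{4.2}$$
with $|I|\le8$, and integrate in $z$. We have $K_as=0$, and the commutators $[K_a,\partial_\alpha]$ are constant combinations of the components of $\partial$. Using also $H^1_z\subset L^\infty_z$ we get
$$\sup_y\big\|[w]_8\big\|_{L^2_z}+M(s)\le C\delta/s\quad\text{on }\mathcal H_s.\tag{4.3}$$
So there is $\delta_0>0$ such that $\delta\le\delta_0$ implies $M\le c_0$. Lemmas 2.2 and 3.3 then apply.

The bound (4.3) just fails to be integrable. Dispersion in $z$ gives the missing gain.

**Lemma 4.1.** *If $\delta\le\delta_0$, then $\int_{s_0}^{s_1}M(s)\,ds\le C\delta$, with $C$ independent of $s_1$.*

*Proof.* Fix an interval $\mathcal I=[S,S']\subset[s_0,s_1]$ with $S'\le2S$. In the coordinates $(s,p)$,
$$\Box=\partial_s^2+\frac2s\partial_s-\frac1{s^2}\Delta_H,\qquad\Delta_H=K_1^2+K_2^2-\Omega^2,\qquad\Omega=\frac{y_1}tK_2-\frac{y_2}tK_1 .$$
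The functions $y_b/t$ and $K_a(y_b/t)$ are bounded, so $|\Delta_Hf|\le Cs[f]_1$.

Let $f=D_j\Gamma^Iw$ with $j+|I|\le10$. On each ray $p=\mathrm{const}$,
$$f_{ss}+L_jf=F:=-\frac2sf_s+\frac1{s^2}\Delta_Hf+D_j\Gamma^I\mathcal N .$$
By (2.5), (2.6), part 1 of Lemma 2.2 and (4.3),
$$\sum_{i\le3}|\partial_z^iF|\le Cs^{-1}[w]_{14}.$$
Lemma 3.1 with $\varrho=\rho_j$ gives, for each $p$,
$$\|f_z(\cdot,p,\cdot)\|_{L^6(\mathcal I,L^\infty_z)}\le C\big\|[w]_{14}(S,p,\cdot)\big\|_{L^2_z}+\frac CS\int_{\mathcal I}\big\|[w]_{14}(s,p,\cdot)\big\|_{L^2_z}ds .$$
By (4.1), the $L^2(d\mu)$ norm of the right side is at most $C\delta/S$.

Now let
$$B(s)=\sum_{|I|\le8}\sup_{\mathcal H_s}|\partial_zZ^Iw| .$$
By (3.2) and (2.7),
$$B(s)\le C\sum_{j+|I|\le10}\big\|\partial_zD_j\Gamma^Iw(s)\big\|_{L^2(d\mu;\,L^\infty_z)}.$$
Since $6\ge2$, Minkowski's inequality yields
$$\|B\|_{L^6(\mathcal I)}\le C\delta/S.\tag{4.4}$$

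If $g$ is one of the functions (4.2) with $|I|\le7$, then $|g_z|\le B$, and $\|g\|_{L^2_z}\le C\delta/s$ by (4.3). Since $\|g\|_{L^\infty_z}^3\le3\int g^2|g_z|\,dz$, we get
$$M(s)\le C(\delta/s)^{2/3}B(s)^{1/3}.$$
Hölder's inequality and (4.4) give
$$\int_{\mathcal I}M\,ds\le C(\delta/S)^{2/3}(\delta/S)^{1/3}S^{17/18}=C\delta S^{-1/18}.$$
We conclude by summing over $S=2^ns_0$. ∎

**Proposition 4.2.** *For small $\epsilon$ the function $w$ is defined for all $t\ge s_0$, satisfies $|w_z|\le1/2$, and*
$$\sup_{s\ge s_0}\mathcal E(s)+\int_{s_0}^\infty M(s)\,ds\le C\epsilon,\tag{4.5}$$
$$\int_{s_0}^\infty\big(\|\mathcal N\|_s+\|D_1\mathcal N\|_s+\|G\|_s\big)ds\le C\epsilon^2.\tag{4.6}$$

*Proof.* By (2.2), $\mathcal E(s_0)\le C\epsilon$. Suppose that $w$ is defined up to $s_1$ and that $\delta\le\delta_0$. Apply Lemma 3.3 to all $f=D_j\Gamma^Iw$ with $j+|I|\le14$. By part 2 of Lemma 2.2, (2.7) and Lemma 4.1,
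$$\delta^2\le C\epsilon^2+C\delta^2\int_{s_0}^{s_1}M\,ds\le C\epsilon^2+C\delta^3 .$$
After decreasing $\delta_0$, this gives $\delta\le C\epsilon$. For small $\epsilon$ we thus have $\delta\le\delta_0/2$.

In the same region $\partial_{x_3}\Phi^{-1}(\phi)=1/q\ge2/3$. The function $\phi$ is globally smooth, and it equals $\Phi$ outside a compact subset of each region $s_0\le s\le s_2$. So the condition $\partial_{x_3}\phi>0$ cannot be lost at a finite value of $s$ while these bounds hold. Since $\mathcal E$ is continuous, the continuity argument gives (4.5). Part 1 of Lemma 2.2 then gives (4.6). ∎

## §5 Pointwise decay and scattering

**Lemma 5.1.** *For $t\ge t_1$ we have $|w_z|\le C\epsilon t^{-1}$ and $|w|\le C\epsilon t^{-1}\log^2t$.*

*Proof.* By (3.1) and (4.5), $\|w_z(t,y,\cdot)\|_{H^1}\le C\epsilon/t$. This gives the first bound. Since $w=0$ for $|z|\ge t$, it also gives $\|w(t,y,\cdot)\|_{L^2}\le C\epsilon$.

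Let $P_\lambda$ and $P_{\le\lambda}$ be the spectral projections of $\sqrt L$ on $(\lambda/2,\lambda]$ and $[0,\lambda]$. They act in $z$ only. We use
$$\|g\|_{L^\infty}^2\le2\|g\|_{L^2}\|g_z\|_{L^2},\qquad\|g_z\|_{L^2}\approx\|\sqrt Lg\|_{L^2}.\tag{5.1}$$
These imply that both projections have norm at most $C\lambda^{1/2}$ from $L^2$ to $L^\infty$, and by duality from $L^1$ to $L^2$. They also imply
$$|(1-P_{\le1})w|+|P_{\le\lambda}w|\le C\epsilon/t\qquad\text{for }\lambda\le t^{-2}.\tag{5.2}$$

Let $\lambda\le1$ and $|J|\le2$. The function $f=P_\lambda K^Jw$ solves $\Box f+Lf=P_\lambda K^J\mathcal N$. By (2.2) and the support condition, $E(f,s_0)\le C\epsilon\lambda^{1/2}$. By Lemma 2.2, (4.3) and (4.5),
$$\|P_\lambda K^J\mathcal N\|_s\le C\lambda^{1/2}\|K^J\mathcal N\|_{L^2_yL^1_z}\le C\lambda^{1/2}\sup_y\big\|[w]_7\big\|_{L^2_z}\,\mathcal E(s)\le C\lambda^{1/2}\epsilon^2/s .$$
So (3.3) gives $E(f,s)\le C\epsilon\lambda^{1/2}\log s$. By (5.1) and (3.1),
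$$\|P_\lambda w\|_{L^\infty_z}\le C\lambda^{-1/2}\|\partial_zP_\lambda w\|_{L^2_z}\le C\epsilon t^{-1}\log t .$$
Sum over the $O(\log t)$ dyadic numbers $\lambda\in(t^{-2},1]$ and use (5.2). ∎

**Lemma 5.2.** *For $t\ge t_1$,*
$$\|w(t)\|_{L^2}+\|\nabla_{t,x}w(t)\|_{L^2}+\|\nabla_{t,x}w_z(t)\|_{L^2}\le C\epsilon.\tag{5.3}$$
*There is a solution $w_+$ of $\Box w_++Lw_+=0$ such that $(w-w_+,\partial_tw-\partial_tw_+)\to0$ in $H^1\times L^2$ as $t\to\infty$.*

*Proof.* Write $\Lambda=\Lambda_0$, and for $j=0,1$ set
$$U=w+i\Lambda^{-1}(w_t-G_0),\qquad V_j=(\Lambda_j+i\partial_t)D_jw .$$
By Sobolev's inequality and duality, $\Lambda^{-1}$ maps $L^{6/5}$ to $L^2$. So these functions belong to $L^2$, and by (2.2) they have norm $O(\epsilon)$ at $t=t_1$. By Lemma 2.1,
$$(\partial_t+i\Lambda)U=G_0+i\Lambda^{-1}\rho^{-1}\operatorname{div}\big(\rho\,(G_1,G_2,G_3)\big),\qquad(\partial_t+i\Lambda_j)V_j=iD_j\mathcal N .$$
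Let $g,f$ be as in Lemma 3.4, with $j=0$ in the case of $U$. Then $e^{-it\Lambda_j}g=if_t$. Taking inner products in $L^2(\rho_jdx)$ and integrating the divergence by parts, we get
$$\Big|\frac d{dt}\langle e^{it\Lambda}U,g\rangle\Big|\le C\!\int|G|\,|\nabla_{t,x}f|\,dx,\qquad\Big|\frac d{dt}\langle e^{it\Lambda_j}V_j,g\rangle\Big|\le C\!\int|D_j\mathcal N|\,|f_t|\,dx .$$
By Lemma 3.4 and (4.6), the norms of $U(t)$ and $V_j(t)$ are $O(\epsilon)$. This gives (5.3). By dominated convergence, $e^{it\Lambda}U$ and $e^{it\Lambda}V_0$ have limits $U_+$ and $V_+$ in $L^2$.

We have $V_0=\Lambda U+iG_0$, and $\|G_0(t)\|_{L^2}\to0$ by Lemma 5.1 and (5.3). Since $\Lambda$ is closed, $U_+\in H^1$ and $V_+=\Lambda U_+$. The function $w_+=\operatorname{Re}(e^{-it\Lambda}U_+)$ has the required properties. ∎

*Proof of Theorem 1.1.* It suffices to consider $t\ge t_1$. Let $\Theta(y,z)=(y,z+w(t,y,z))$ and $\chi=-\Phi'w$. By (2.1),
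$$\psi\circ\Theta=\Phi(z)-\Phi(z+w),\quad\psi_\alpha\circ\Theta=-\frac{\Phi'(z)w_\alpha}q,\quad\psi_{x_3}\circ\Theta=\frac{\Phi'(z)}q-\Phi'(z+w).$$
The Jacobian $q$ of $\Theta$ lies in $[1/2,3/2]$. So (1.3) and (1.4) follow from Lemmas 5.1 and 5.2.

Let $\partial^\beta$ be a spacetime derivative of order $0$ or $1$. The same identities give
$$|(\partial^\beta\psi)\circ\Theta-\partial^\beta\chi|\le C(|w|+|w_z|)(|w|+|\nabla_{t,x}w|),$$
and the right side tends to $0$ in $L^2$. The maps $z\mapsto z+\tau w$, $0\le\tau\le1$, also have Jacobian in $[1/2,3/2]$. Hence, by (5.3),
$$\|(\partial^\beta\chi)\circ\Theta-\partial^\beta\chi\|_{L^2}\le C\|w\|_{L^\infty}\|\partial_z\partial^\beta\chi\|_{L^2}\to0 .$$
Thus $\partial^\beta(\psi-\chi)\to0$ in $L^2$. The function $\psi_+=-\Phi'w_+$ solves (1.2), and (1.5) follows from Lemma 5.2. ∎

## §6 Band functions and quasimomentum of $L_\varrho$

Let $\varrho$ be as in Lemma 3.1. In this section and the next, constants depend only on $\varrho$.

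The operator $L_\varrho$ is unitarily equivalent to $h=-\partial_z^2+P$, with $P=(\sqrt\varrho)''/\sqrt\varrho$, and $\inf\sigma(h)=0$. The potential $P$ is not constant. Otherwise it would vanish, and the periodic function $\sqrt\varrho$ would be constant.

The Floquet transform $\tilde g(k,z)=\sum_ng(z+n)e^{-ikn}$, $|k|\le\pi$, decomposes $L_\varrho$ into operators on $(0,1)$ with $k$-quasiperiodic boundary conditions. Let $\omega_j(k)^2$, $j\ge1$, be their eigenvalues in increasing order, with $\omega_j\ge0$. The $\omega_j$ are even, and $\langle\omega_j\rangle\approx j$ by min-max. We call $\sigma_j=\omega_j([0,\pi])$ the $j$-th band.

Let $\mathcal D(\omega)$ be half the trace of the monodromy matrix of $hu=\omega^2u$. It is entire of exponential type and bounded on $\mathbb R$. By Bernstein's inequality, $|\mathcal D'|\le C$ on $\mathbb R$. We need two classical results.

**Theorem 6.1.** *(a) (Marchenko–Ostrovskii [MO].) There is a conformal map $\kappa$ from the upper half plane onto the upper half plane with vertical slits, possibly of length zero, based at the points of $\pi\mathbb Z\setminus\{0\}$. It is continuous up to $\mathbb R$, satisfies $\cos\kappa=\mathcal D$ and $\kappa(i\tau)/(i\tau)\to1$ as $\tau\to+\infty$, and maps $\sigma_j$ increasingly onto $[(j-1)\pi,j\pi]$.*

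*(b) (Borg [B].) If all slits have length zero, that is, if all gaps are closed, then $P$ is constant.*

**Lemma 6.2.** *In the interior of $\sigma_j$,*
$$1\le\kappa'\le C/|\sin\kappa|,\qquad\kappa'''\ge c\,j^{-4}(\kappa')^5 .$$

*Proof.* Let $v=\operatorname{Im}\kappa\ge0$ on $\mathbb R$. For $\omega$ inside a band, the Nevanlinna representation of $\kappa$ gives
$$\kappa'(\omega)=1+\frac1\pi\int\frac{v(\xi)\,d\xi}{(\xi-\omega)^2},\qquad\kappa'''(\omega)=\frac6\pi\int\frac{v(\xi)\,d\xi}{(\xi-\omega)^4}.$$
So $\kappa'\ge1$. The upper bound follows from $\kappa'\sin\kappa=-\mathcal D'$.

By Theorem 6.1(b), $v\not\equiv0$, and hence $\kappa'''\ge c\langle\omega\rangle^{-4}\ge cj^{-4}$. Where $v(\xi)>0$ we have $\cosh v(\xi)=|\mathcal D(\xi)|\le1+C|\xi-\omega|$. Thus $v(\xi)\le C|\xi-\omega|^{1/2}$. Splitting the first integral at $|\xi-\omega|=r$ gives
$$\kappa'-1\le r^2\kappa'''+Cr^{-1/2}.$$
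With $r=(\kappa''')^{-2/5}$ we get $(\kappa')^5\le C(1+\kappa''')\le Cj^4\kappa'''$. ∎

**Lemma 6.3 (dispersive estimate).** *For $n\in\mathbb Z$ and $s\ne0$,*
$$\Big|\int_{-\pi}^\pi e^{i(s\omega_j(k)+nk)}dk\Big|\le Cj^{4/3}|s|^{-1/3}.$$

*Proof.* We may assume $s\ge1$. Since $\kappa(\omega_j(k))\equiv\pm k$ modulo $2\pi$, it is enough to bound
$$\int_{(j-1)\pi}^{j\pi}e^{i(s\omega(\kappa)-n\kappa)}d\kappa=\int_{\sigma_j}e^{i(s\omega-n\kappa(\omega))}\kappa'(\omega)\,d\omega$$
for all $n$, where $\omega(\kappa)$ is the inverse function. By Lemma 6.2, $\kappa'$ is convex. So $\sigma_j$ splits into at most two intervals on which $\kappa'$ is monotone. Fix one of them, and let $J$ be its subinterval on which $s/2\le n\kappa'\le2s$.

Suppose $J$ is not empty. Then $m=s/n\ge1/2$, and $m/2\le\kappa'\le2m$ on $J$. We use the integral in $\omega$. The third derivative of the phase has modulus $n\kappa'''\ge cj^{-4}sm^4$, and the amplitude is monotone and at most $2m$. By van der Corput's lemma, $J$ contributes at most
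$$Cm\,(j^{-4}sm^4)^{-1/3}\le Cj^{4/3}s^{-1/3}.$$

Outside $J$ we use the integral in $\kappa$. The derivative $s/\kappa'-n$ of the phase is monotone, and
$$|s/\kappa'-n|\ge s/(2\kappa')\ge cs|\sin\kappa| .$$
The set where $|\sin\kappa|\le s^{-1/2}$ has measure $O(s^{-1/2})$. The rest consists of a bounded number of intervals, and each contributes $O(s^{-1/2})$ by the first derivative test. ∎

## §7 Proof of Lemma 3.1

For either sign, define
$$T_ja(s,n)=\frac1{2\pi}\int_{-\pi}^\pi e^{i(\pm s\omega_j(k)+nk)}a(k)\,dk .$$
By Lemma 6.3 and the Hardy–Littlewood–Sobolev inequality, $T_jT_j^*$ maps $L^{6/5}_s\ell^1_n$ to $L^6_s\ell^\infty_n$ with norm at most $Cj^{4/3}$. Hence
$$\|T_ja\|_{L^6_s\ell^\infty_n}\le Cj^{2/3}\|a\|_{L^2}.\tag{7.1}$$
We will place the Bloch functions inside $a$, so that no regularity in $k$ is needed.

Write $A=\sqrt{L_\varrho}$. Let $g\in H^\infty$, and let $g_j$ be its component in the $j$-th band. Set $a(k,z)=\varrho\,\partial_z\tilde g_j(k,z)$. For $z\in[0,1]$,
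$$(\varrho\,\partial_ze^{\pm isA}g_j)(z+n)=T_j[a(\cdot,z)](s,n).$$
The eigenvalue equation gives $\partial_za=-\omega_j^2\varrho\,\tilde g_j$ and $\|a\|_{L^2(0,1)}\le C\omega_j\|\tilde g_j\|_{L^2(0,1)}$. So
$$\|a(k,\cdot)\|_{H^1(0,1)}\le Cj\,\omega_j(k)\|\tilde g_j(k,\cdot)\|_{L^2(0,1)}.$$
Using $\sup_{[0,1]}|u|\le\int_0^1(|u|+|u'|)\,dz$, Minkowski's inequality and (7.1), we obtain
$$\|\partial_ze^{\pm isA}g_j\|_{L^6_sL^\infty_z}\le Cj^{5/3}\|Ag_j\|_{L^2}.$$
Since $\sum_jj^{10/3-6}<\infty$, Cauchy–Schwarz in $j$ gives
$$\|\partial_ze^{\pm isA}g\|_{L^6_sL^\infty_z}\le C\|\langle A\rangle^3Ag\|_{L^2}.\tag{7.2}$$

The right side is at most $C(\|Ag\|_{L^2}+\|L_\varrho^2g\|_{L^2})\le C\|g_z\|_{H^3}$. Next apply (7.2) to $A^{-1}1_{(r,\infty)}(A)g$, let $r\to0$, and use Fatou's lemma. We get
$$\|\partial_z\cos(sA)g\|_{L^6L^\infty}\le C\|g_z\|_{H^3},\qquad\Big\|\partial_z\frac{\sin(sA)}Ag\Big\|_{L^6L^\infty}\le C\|g\|_{H^3}.$$
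Lemma 3.1 follows from Duhamel's formula and Minkowski's inequality. ∎

## §8 Travelling waves and proof of Theorem 1.2

*Part 1.* Let $\gamma=(1-c^2)^{-1/2}$, $t'=\gamma(t-cx_3)$ and $x_3'=\pm\gamma(x_3-ct)$. This change of variables preserves (1.1). For the right choice of sign the wave becomes $\Phi(x_3')$, with $\Phi$ as in (H2).

The perturbation is supported in $|x|\le R+|t|$, and this set meets $\{t'=0\}$ in a fixed compact set. As in §2, $\psi$ is $O(\epsilon)$ in $C^{17}$ on bounded time intervals. So Theorem 1.1 applies in the primed variables. On the support of $\psi$ we have $t'\approx t$ for large $t$, and (1.4) follows.

*Part 2.* By [JMMP], the linearized equation has a solution $e^{\mu t}\zeta(x_3-ct)$ with $\operatorname{Re}\mu>0$ and $\zeta\not\equiv0$ bounded. The derivatives of $\zeta$ are bounded as well, by its differential equation.

Let $\mathcal X=H^{19}\times H^{18}$. In the variable $x_3-ct$, the pair $u=(\psi,\psi_t)$ satisfies an autonomous equation. Its nonlinear part is $O(\|u\|_{\mathcal X}^2)$ in $\mathcal X$ for $\|u\|_{\mathcal X}\le1$. Its linear part generates a group $S(t)$, which has finite speed of propagation and commutes with a lattice of translations. Let $\lambda=\lim_{t\to\infty}t^{-1}\log\|S(t)\|$. Cutting off the data of the growing solution outside a ball of radius $C\langle t\rangle$ shows that $\lambda\ge\operatorname{Re}\mu>0$.

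Take a partition of unity made of lattice translates of a function supported in a ball $B$. Let $\mathcal X_B$ be the closure in $\mathcal X$ of the smooth data supported in $B$. Finite speed of propagation gives
$$\|S(t)\|\le C\langle t\rangle^{3/2}\|S(t)\|_{\mathcal X_B\to\mathcal X}.$$
By Banach–Steinhaus there is $u_0\in\mathcal X_B$ such that $e^{-3\lambda t/4}\|S(t)u_0\|$ is unbounded on $t\ge0$. Choose $T_n\to\infty$ such that this function attains its maximum over $[0,T_n]$ at $T_n$. For a small fixed $\eta_0$ set
$$\delta_n=\eta_0/\|S(T_n)u_0\|\le Ce^{-3\lambda T_n/4}.$$
Then $\delta_n\|S(t)u_0\|\le\eta_0e^{-3\lambda(T_n-t)/4}$ on $[0,T_n]$.

Let $u$ be the nonlinear solution with data $\delta_nu_0$. Since $\|S(t)\|\le Ce^{5\lambda t/4}$ and $5/4<3/2$, Duhamel's formula and a continuity argument give
$$\|u(t)\|_{\mathcal X}\le2\eta_0e^{-3\lambda(T_n-t)/4}\ \text{ on }[0,T_n],\qquad\|u(T_n)\|_{\mathcal X}\ge\eta_0-C\eta_0^2\ge\eta_0/2 .$$
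On the other hand,
$$\|\psi_{tt}-\Delta\psi+\psi\|_{H^{18}}\le C\|\psi\|_{H^{18}}\le C\|\psi\|_{H^{19}}^{18/19}\|\psi\|_{L^2}^{1/19}.$$
The energy inequality for the free Klein–Gordon equation therefore gives
$$\eta_0/2\le C\delta_n+C\eta_0^{18/19}\sup_{[0,T_n]}\|\psi\|_{L^2}^{1/19}.$$
So there is $\eta>0$ with $\sup_{[0,T_n]}\|\psi\|_{L^2}\ge2\eta$ for large $n$, and $T_n\le C|\log\delta_n|$. By continuous dependence we may replace $\delta_nu_0$ by smooth data supported in $B$, with $2\eta$ replaced by $\eta$.

Finally, up to time $T_n$ the support of $\psi(t)$ has volume $O(|\log\epsilon|^3)$. So $\|\psi\|_{L^\infty}$ reaches a fixed multiple of $|\log\epsilon|^{-3/2}$, and (1.4) fails. ∎
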